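\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Ent}{\mathrm{Ent}_\mu}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\cD}{\mathcal D}
\newcommand{\tP}{\tilde P}

\title{Dimensional contraction of the heat flow on arbitrary length spaces:\\ linearity and the optimal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bolley, Gentil, Guillin and Kuwada characterized the curvature-dimension condition by a same-time Wasserstein contraction of the heat flow, within a class of spaces assumed in advance to be Riemannian. We show that the contraction alone characterizes $\RCD(R,m)$ spaces among all metric measure length spaces. It forces the linearity of the heat flow, the Sobolev-to-Lipschitz property, the volume growth bound and local compactness. We also determine the optimal form of the contraction, which is strictly stronger than the known one whenever $R\neq0$. Under the usual volume growth bound, linearity already follows from the dimension-free contraction.
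\end{abstract}

\section*{Introduction}

A lower bound on the Ricci curvature can be read from the way two solutions of the heat equation approach each other. By a theorem of von Renesse and Sturm \cite{vRS}, a complete Riemannian manifold with volume measure $\mu$ has Ricci curvature at least $R$ exactly when its heat flow $(P_t)$ satisfies
\begin{equation}\label{contr}
W_2(P_tf\mu,P_tg\mu)\le e^{-Rt}\,W_2(f\mu,g\mu)
\end{equation}
for all $t\ge0$ and all probability densities $f,g$. An upper bound $m$ on the dimension has been brought into \eqref{contr} in two ways.
\begin{itemize}
\item The two solutions can be compared at different times. Erbar, Kuwada and Sturm \cite{EKS} and Kuwada \cite{K15} characterized the curvature-dimension condition in this way.
\item They can be compared at the same time, with a corrective term involving the difference of their entropies. This was done in Euclidean space in \cite{BGG} and on compact manifolds in \cite{Ge}. Bolley, Gentil, Guillin and Kuwada \cite{BGGK} then proved that two inequalities of this kind are equivalent to the curvature-dimension condition.
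\end{itemize}

The theorem of \cite{BGGK} concerns locally compact Riemannian energy measure spaces with Gaussian volume growth. In particular it assumes that the heat flow is linear and that the Sobolev-to-Lipschitz property holds. Its dimension-free predecessor \cite[Cor.~3.18]{AGS15} makes these two assumptions as well. On a general metric measure space the heat flow is nonlinear, and the following is known about these hypotheses.
\begin{itemize}
\item The evolution variational inequality for the entropy, which implies \eqref{contr}, forces linearity \cite{AGS14}. Han and Liu \cite{HL} recently obtained another criterion, in terms of Wasserstein barycenters.
\item Ohta and Sturm \cite{OS} proved that \eqref{contr} fails on $\R^n$ with a smooth, strongly convex, non-Euclidean norm. We know of no counterpart of their theorem for general metric measure spaces.
\item Picerni \cite{Pi} showed that the growth bound follows from the Bochner inequality, once linearity and the Sobolev-to-Lipschitz property are granted.
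\end{itemize}

In this paper we improve the theorem of \cite{BGGK} in both directions. On a length space, all its structural assumptions turn out to be consequences of the weaker of its two inequalities. Moreover the stronger inequality can be replaced by a better one, which is optimal for every value of the curvature, the dimension, the distance and the entropy difference.

Section~\ref{s:main} states the results. Section~\ref{s:direct} proves the new inequality and its optimality. Section~\ref{s:strategy} explains the idea of the converse on a normed space. The converse is proved in Section~\ref{s:linear}, which deals with linearity, and in Section~\ref{s:rcd}, which deals with the other hypotheses. Section~\ref{s:hyp} discusses the assumptions that remain.

\section{Main results}\label{s:main}

A \emph{metric measure space} $(X,d,\mu)$ is a complete separable metric space with a Borel measure of full support which is finite on bounded sets. We fix $o\in X$ and write $B_r=B_r(o)$ for open balls, $\|\cdot\|_p$ for the norm of $L^p=L^p(\mu)$, $|\nabla f|$ for the local Lipschitz constant of $f$, and $\Lip_{bs}$ for the Lipschitz functions with bounded support. The Cheeger energy of $f\in L^2$ is
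\[
\Ch(f)=\inf\Big\{\liminf_n\frac12\int|\nabla f_n|^2d\mu:\ f_n\in\Lip_{bs},\ f_n\to f\text{ in }L^2\Big\}.
\]
On its domain $W^{1,2}$ it equals $\frac12\int|Df|^2d\mu$, where $|Df|$ is the minimal weak upper gradient. The \emph{heat flow} $(P_t)_{t\ge0}$ is the gradient flow of the convex functional $\Ch$ in $L^2$. It is positively homogeneous and order preserving, and it contracts every $L^p$ distance, so it extends to $L^1$ \cite[Sec.~4]{AGS13}. It is linear exactly when $\Ch$ is a quadratic form, and its generator is then denoted by $\Delta$.

\begin{definition}\label{d:rcd}
Let $R\in\R$ and $m\in(0,\infty]$. The space is $\RCD(R,m)$ if:
\begin{itemize}
\item[(a)] for some $\alpha_0>0$,
\begin{equation}\label{growth}
\int e^{-\alpha_0d(o,x)^2}d\mu(x)<\infty;
\end{equation}
\item[(b)] $\Ch$ is a quadratic form;
\item[(c)] every $f\in W^{1,2}$ with $|Df|\le1$ has a $1$-Lipschitz version (the Sobolev-to-Lipschitz property);
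\item[(d)] for $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$, and $0\le g\in D(\Delta)\cap L^\infty$ with $\Delta g\in L^\infty$,
\[
\frac12\int|Df|^2\Delta g\,d\mu-\int\langle Df,D\Delta f\rangle g\,d\mu\ge\int\Big(R|Df|^2+\frac1m(\Delta f)^2\Big)g\,d\mu .
\]
\end{itemize}
\end{definition}

Condition (d) is the weak $CD(R,m)$ condition of \cite{BGGK}. For $m>1$ the definition agrees with the one by optimal transport \cite{AGS15,EKS,AMS,CM,Li}. In particular $\RCD$ spaces are length spaces.

Let $\cD$ be the set of probability densities $f$ such that $f\mu$ belongs to the Wasserstein space $\mathcal P_2(X)$. Let $\Ent(f)=\int f\log f\,d\mu$ if $f\log f\in L^1$, and $+\infty$ otherwise. For $f,g\in\cD$ we write throughout
\[
w(t)=W_2^2(P_tf\mu,P_tg\mu),\qquad a(t)=\Ent(P_tf)-\Ent(P_tg).
\]
An inequality involving these quantities includes the requirement that its terms make sense: $P_t$ maps $\cD$ to $\cD$, the entropies that appear are finite for almost every time, and the integrands are integrable.

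For $\kappa<\pi^2$ and $b\in\R$ let
\[
S(\kappa,b)=\frac{2\sqrt\kappa}{\sin\sqrt\kappa}\,\big(\cosh b-\cos\sqrt\kappa\big).
\]
This is read with hyperbolic functions if $\kappa<0$, and $S(0,b)=2(\cosh b-1)$. We put $S=+\infty$ if $\kappa\ge\pi^2$. For $1<m<\infty$, $r\ge0$ and $a\in\R$ define
\begin{equation}\label{Phi}
\Phi(r,a)=\Phi_{R,m}(r,a)=\min_{b\in\R}\Big\{S\big(0,a-(m-1)b\big)+(m-1)\,S\Big(\frac{Rr}{m-1},b\Big)\Big\}.
\end{equation}

\begin{theorem}[Contraction characterizes $\RCD(R,m)$ among length spaces]\label{t:main}
Let $(X,d,\mu)$ be a metric measure space such that $(X,d)$ is a length space. Let $R\in\R$ and $1<m<\infty$. The following are equivalent:
\begin{itemize}
\item[(i)] the space is $\RCD(R,m)$;
\item[(ii)] for all $f,g\in\cD$ and $t\ge0$,
\begin{equation}\label{sharp}
W_2^2(P_tf\mu,P_tg\mu)\le W_2^2(f\mu,g\mu)-2\int_0^t\Phi\big(w(u),a(u)\big)\,du;
\end{equation}
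\item[(iii)] for all $f,g\in\cD$ and $t\ge0$,
\begin{equation}\label{weak}
W_2^2(P_tf\mu,P_tg\mu)\le e^{-2Rt}W_2^2(f\mu,g\mu)-\frac2m\int_0^te^{-2R(t-u)}a(u)^2\,du.
\end{equation}
\end{itemize}
\end{theorem}

Inequality \eqref{weak} is the weaker inequality of \cite[Thm.~1]{BGGK}. The stronger one there is the integrated form of $\frac12w'\le-mS(Rw/m,a/m)$, whereas \eqref{sharp} reads $\frac12w'\le-\Phi(w,a)$. We shall see that
\begin{equation}\label{order}
\Phi(r,a)\ \ge\ mS\Big(\frac{Rr}m,\frac am\Big)\ \ge\ Rr+\frac{a^2}m,
\end{equation}
and that the first inequality is strict whenever $Rr\ne0$ and the middle term is finite. For $R>0$ and $\ell<\pi\sqrt{(m-1)/R}$ one has
\[
\Phi(\ell^2,0)=2\ell\sqrt{R(m-1)}\,\tan\Big(\frac\ell2\sqrt{\frac R{m-1}}\Big).
\]
This is the rate familiar from couplings of Brownian motions on manifolds \cite{Cr}. No further improvement is possible.

\begin{proposition}[Optimality]\label{p:opt}
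Let $\Psi:[0,\infty)\times\R\to(-\infty,\infty]$ be lower semicontinuous. If \eqref{sharp} holds with $\Psi$ in place of $\Phi$ on every $\RCD(R,m)$ space, then $\Psi\le\Phi$.
\end{proposition}

The main step of the converse does not involve the dimension. It needs no length, compactness or curvature assumption, and no smoothness or strict convexity of the tangent norms.

\begin{theorem}[Contraction forces linearity]\label{t:linear}
Let $(X,d,\mu)$ be a metric measure space satisfying \eqref{growth}. If, for some $R\in\R$, \eqref{contr} holds for all $f,g\in\cD$ and $t\ge0$, then $\Ch$ is a quadratic form.
\end{theorem}

\begin{corollary}\label{c:infty}
A metric measure space is $\RCD(R,\infty)$ if and only if it satisfies \eqref{growth}, the Sobolev-to-Lipschitz property, and \eqref{contr} for all $f,g\in\cD$ and $t\ge0$.
\end{corollary}

In particular, a complete reversible Finsler manifold with a smooth positive measure satisfying \eqref{growth} can satisfy \eqref{contr} only if it is Riemannian.

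\section{Proof of Theorem~\ref{t:main}: the direct implications}\label{s:direct}

We start with the properties of $S$ and $\Phi$.

\begin{lemma}\label{l:S}
(a) Let $y$ be positive and continuous near $[0,1]$, with $y''+\kappa y\le0$ in the sense of distributions, and let $k=-\log y$. Then $\kappa<\pi^2$ and
\[
k'_-(1)-k'_+(0)\ge S\big(\kappa,k(1)-k(0)\big),
\]
with equality if $y''+\kappa y=0$.

(b) The functions $S$ and $\Phi$ are convex and continuous with values in $(-\infty,+\infty]$. Moreover \eqref{order} holds, with the strictness stated there.
\end{lemma}

\begin{proof}
(a) By Sturm comparison, $\kappa<\pi^2$ and $y\ge\bar y$ on $[0,1]$, where
\[
\bar y(s)=\frac{y(0)\sin((1-s)\sqrt\kappa)+y(1)\sin(s\sqrt\kappa)}{\sin\sqrt\kappa}.
\]
The two functions agree at $0$ and $1$. So $k'_-(1)-k'_+(0)\ge\bar y'(0)/y(0)-\bar y'(1)/y(1)$, and the right-hand side equals $S(\kappa,k(1)-k(0))$.

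(b) For $\kappa<\pi^2$,
\[
\frac{\sqrt\kappa}{\sin\sqrt\kappa}=\prod_{j\ge1}\Big(1-\frac\kappa{j^2\pi^2}\Big)^{-1},\qquad
-\sqrt\kappa\cot\sqrt\kappa=-1+2\sum_{j\ge1}\frac\kappa{j^2\pi^2-\kappa}.
\]
The first function is log-convex, as is $\cosh$, and the second is strictly convex. Thus $S$ is the sum of a convex function of $(\kappa,b)$ and a strictly convex function of $\kappa$. Also $S(\kappa,b)\ge S(\kappa,0)\to\infty$ as $\kappa\uparrow\pi^2$. It follows that the minimum in \eqref{Phi} is attained, and that $S$ and $\Phi$ are convex and continuous.

The point $(Rr/m,a/m)$ is the average of $(0,a-(m-1)b)$ and $(Rr/(m-1),b)$ with weights $1/m$ and $(m-1)/m$. This gives the first inequality in \eqref{order} and its strictness. For the second, take $k=-\log\bar y$ with $k(1)-k(0)=b$. Then $k''=\kappa+k'^2$, so $S(\kappa,b)=\kappa+\int_0^1k'^2\ge\kappa+b^2$.
\end{proof}

\subsubsection*{Proof of (i) $\Rightarrow$ (ii)}

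We use two known results. First, on an $\RCD(R,\infty)$ space the heat flow is the gradient flow of the entropy in the sense of the evolution variational inequality \cite{AGS14,AGMR}. For $f\in\cD$ the curve $t\mapsto P_tf\mu$ is continuous in $\mathcal P_2(X)$. For $t>0$ it is locally Lipschitz, has finite entropy, and satisfies
\begin{equation}\label{evi}
\frac{d^+}{dt}\frac12W_2^2(P_tf\mu,\eta)+\frac R2W_2^2(P_tf\mu,\eta)\le\Ent(\eta)-\Ent(P_tf)
\end{equation}
for all $\eta\in\mathcal P_2(X)$, where $d^+/dt$ is the upper right derivative. The entropy is lower semicontinuous, and $R$-convex along every geodesic.

Second, we use the decomposition of Cavalletti and Milman \cite[Sec.~1.3 and Part~III]{CM}, extended to infinite measures by Li \cite[Sec.~4]{Li}. It applies because $\RCD$ spaces are essentially non-branching \cite{RS}. Let $\eta_0,\eta_1\in\mathcal P_2(X)$ be absolutely continuous measures on an $\RCD(R,m)$ space. Let $\Pi$ be their optimal plan on geodesics $\gamma:[0,1]\to X$, and $\eta_s=\rho_s\mu$ its marginal at time $s$. Then, for suitable versions of the densities and $\Pi$-almost every $\gamma$, of length $\ell$,
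\begin{equation}\label{LY}
\frac1{\rho_s(\gamma_s)}=L(s)\,y(s)^{m-1}\quad\text{on }(0,1),\qquad L''\le0,\qquad y''+\frac{R\ell^2}{m-1}\,y\le0,
\end{equation}
with $L$ and $y$ positive and continuous. When $\ell=0$ the left-hand side is constant.

Fix $t>0$. Take $\eta_0=P_tg\mu$ and $\eta_1=P_tf\mu$, and let $H(s)=\Ent(\eta_s)$. This function is $Rw(t)$-convex and continuous on $[0,1]$. Let $0<s<1/2$ and $\tau=1-2s$. For $t'\ge t$, the triangle and Cauchy--Schwarz inequalities give
\[
w(t')\le\frac1sW_2^2(P_{t'}g\mu,\eta_s)+\frac1\tau W_2^2(\eta_s,\eta_{1-s})+\frac1sW_2^2(\eta_{1-s},P_{t'}f\mu),
\]
with equality at $t'=t$. By \eqref{evi} and the semiconvexity of $H$,
\begin{equation}\label{dini}
\frac12\frac{d^+w}{dt}\le\frac{H(s)-H(0)}s+\frac{H(1-s)-H(1)}s+O(s)\le H'_+(s)-H'_-(1-s)+O(s).
\end{equation}

Let $h_\gamma(s)=\log\rho_s(\gamma_s)$, so that $H(s)=\int h_\gamma(s)\,d\Pi$. By \eqref{LY} the function $h_\gamma$ is $R\ell^2$-convex. Hence its one-sided derivatives integrate to those of $H$, by monotone convergence. Rescale $[s,1-s]$ to $[0,1]$ and apply Lemma~\ref{l:S}(a) to $L$ and to $y$. By the definition of $\Phi$,
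\[
\tau\big((h_\gamma)'_-(1-s)-(h_\gamma)'_+(s)\big)\ge\Phi\big(\tau^2\ell^2,h_\gamma(1-s)-h_\gamma(s)\big).
\]
Since $\int\ell^2d\Pi=w(t)$, Jensen's inequality yields
\[
\tau\big(H'_-(1-s)-H'_+(s)\big)\ge\Phi\big(\tau^2w(t),H(1-s)-H(s)\big).
\]
Letting $s\to0$ in \eqref{dini} we get $\frac12d^+w/dt\le-\Phi(w(t),a(t))$. The function $w$ is continuous on $[0,\infty)$ and locally Lipschitz on $(0,\infty)$, and $\Phi(w,a)\ge Rw$. So we may integrate, which gives \eqref{sharp}.\qed

\subsubsection*{Proof of (ii) $\Rightarrow$ (iii)}

By the semigroup property, $w(t)+2\int_0^t\Phi(w,a)\,du$ is nonincreasing. Hence $w$ has locally bounded variation, and \eqref{order} gives $w'\le-2Rw-\frac2ma^2$ in the sense of measures. Multiplying by $e^{2Rt}$ and integrating gives \eqref{weak}.\qed

\subsubsection*{Proof of Proposition~\ref{p:opt}}

By semicontinuity it is enough to prove $\Psi(\ell^2,a)\le\Phi(\ell^2,a)$ when $\ell>0$ and $\kappa=R\ell^2/(m-1)<\pi^2$. Let $b$ attain the minimum in \eqref{Phi}, and put $a_1=a-(m-1)b$ and $\lambda=e^{-a_1}$. Let $y$ solve
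\[
y''+\frac R{m-1}y=0,\qquad y(0)=1,\qquad y(\ell)=e^{-b}.
\]
It is positive on some interval $X=[-\delta,\ell+\delta]$. With $\mu=y^{m-1}dx$ this interval is an $\RCD(R,m)$ space, and $\Delta=\partial_x^2+(m-1)(y'/y)\partial_x$ with Neumann conditions.

Let $g\in\cD$ be smooth and supported in $(-\varepsilon,\varepsilon)$, and let $f\mu$ be the image of $g\mu$ under $x\mapsto\ell+\lambda x$. As $\varepsilon\to0$, a change of variables gives $w(0)\to\ell^2$ and $a(0)\to-\log\lambda+(m-1)b=a$. The functions
\[
\varphi(x)=\frac{1-\lambda}2x^2-\ell x,\qquad\psi(z)=\frac{z^2}2-\frac{(z-\ell)^2}{2\lambda}
\]
satisfy $\varphi(x)+\psi(z)\le(x-z)^2/2$, with equality when $z=\ell+\lambda x$. Thus $w(t)/2\ge\int\varphi P_tg\,d\mu+\int\psi P_tf\,d\mu$, with equality at $t=0$. Both $w$ and $a$ are continuous at $0$. So the assumption on $\Psi$ gives, as $t\to0$,
\[
-\Psi\big(w(0),a(0)\big)\ge\int g\,\Delta\varphi\,d\mu+\int f\,\Delta\psi\,d\mu,
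\]
where $\Delta$ denotes the differential operator. As $\varepsilon\to0$ the right-hand side tends to
\[
2-\lambda-\frac1\lambda+(m-1)\ell\Big(\frac{y'(\ell)}{y(\ell)}-\frac{y'(0)}{y(0)}\Big)=-S(0,a_1)-(m-1)S(\kappa,b)=-\Phi(\ell^2,a),
\]
by the equality case of Lemma~\ref{l:S}(a). The lower semicontinuity of $\Psi$ concludes the proof.\qed

\section{Strategy for the converse}\label{s:strategy}

This section is formal and is not used in the proofs.

\subsection{The case of a smooth norm}

Consider a flat torus with a smooth norm, and let $q(\xi)=|\xi|^2/2$ on covectors, so that $\Delta f=\mathrm{div}\,q'(Df)$. Although the heat flow is nonlinear, it satisfies $P_t(1+\varepsilon F)=1+\varepsilon P_tF$. Near the constant density, $W_2$ is approximated by the norm dual to $\|Df\|_2$, as in \cite{OV}. So \eqref{contr} makes $P_t$ a contraction for this dual norm. Differentiate at $t=0$ with initial data $G$ and $G+sv$, where $v=-\Delta\phi$, and let $s\to0$. This gives
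\[
\int q''(DG)(D\phi,Dv)\,dx\ge R\int|D\phi|^2dx\qquad\text{for all }G\text{ and }\phi.
\]

For a Euclidean norm, $G$ disappears and this is the integrated Bochner inequality. In general, add to $v$ a saw-tooth function of $\phi$, with tiny height and slopes $\pm M$. Then $\phi$ hardly changes, while the left-hand side changes by $M\int\pm q''(DG)(D\phi,D\phi)\,dx$. On each of the two sets where the sign is $+$ or $-$, we can prescribe $DG$ up to sign, again by means of saw-tooth functions. Letting $M\to\infty$ shows that $q''(\xi)(\zeta,\zeta)$ does not depend on $\xi$. Hence $q$ is quadratic. Such oscillations are the laminates of the calculus of variations.

\subsection{What changes on a metric measure space}

There are three difficulties. The constant density may have infinite mass, so it has to be approximated. The function $q$ may have no second derivative, so we work with second differences. Finally, without uniform convexity, a small change of $\Delta\phi$ may change $D\phi$ a great deal. We shall obtain the required convergence of $D\phi$ from the contraction itself.

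Once the flow is known to be linear, we apply the dimensional term to a \emph{mixture} of two densities. This shows that heat kernels centered at nearby points overlap, which leads to the Sobolev-to-Lipschitz property.

\section{Contraction forces linearity}\label{s:linear}

In this section we prove Theorem~\ref{t:linear}, and we assume \eqref{growth} and \eqref{contr}.

\subsection{Framework}

The following facts hold on every metric measure space; see \cite[Secs.~3 and~4]{AGS13} and \cite[Sec.~2.2]{Gi}.
\begin{itemize}
\item[(C1)] The differential $D$ is a linear map from $W^{1,2}$ to the cotangent module. The elements $\xi$ of this module can be multiplied by bounded Borel functions, and have a pointwise norm $|\xi|\in L^2$. We write $\|\xi\|_2$ for the $L^2$ norm of $|\xi|$, and $q(\xi)=|\xi|^2/2$. Thus $\Ch(f)=\int q(Df)\,d\mu$.
\item[(C2)] A Lipschitz function $\chi$ with $\chi,|\nabla\chi|\in L^2$ belongs to $W^{1,2}$, and $|D\chi|\le|\nabla\chi|$. If it is bounded, then $D(\chi f)=\chi Df+fD\chi$ for $f\in W^{1,2}$. If $N\subset\R$ is Lebesgue negligible, then $Df=0$ almost everywhere on $f^{-1}(N)$. If $\theta$ is Lipschitz and $\theta(0)=0$, then $D\theta(f)=\theta'(f)Df$.
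\item[(C3)] If $f_n\to f$ in $L^2$ and $|Df_n|\rightharpoonup k$ weakly in $L^2$, then $f\in W^{1,2}$ and $|Df|\le k$. For each $f\in W^{1,2}$ there are $f_n\in\Lip_{bs}$ with $f_n\to f$ and $|\nabla f_n|\to|Df|$ in $L^2$.
\item[(C4)] For $F\in L^2$ the curve $t\mapsto P_tF$ is continuous in $L^2$, and locally Lipschitz for $t>0$. It satisfies $-\frac d{dt}P_tF\in\partial\Ch(P_tF)$ for almost every $t$, and $\int_0^\infty\|DP_tF\|_2^2\,dt\le\|F\|_2^2$. For $H\in W^{1,2}$,
\[
\tfrac12\|P_tF-H\|_2^2-\tfrac12\|F-H\|_2^2\le t\big(\Ch(H)-\Ch(P_tF)\big).
\]
\item[(C5)] For bounded Lipschitz $\psi$, let $Q_s\psi(x)=\inf_y\{\psi(y)+d(x,y)^2/2s\}$. This function is bounded and Lipschitz in $(s,x)$. For every $x$ and almost every $s$ it satisfies $\partial_sQ_s\psi+\frac12|\nabla Q_s\psi|^2\le0$. Moreover $\liminf_{s\to0}(Q_s\psi-\psi)/s\ge-\frac12|\nabla\psi|^2$. For measures of equal mass and finite second moment,
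\[
\frac1{2s}W_2^2(\nu_1,\nu_0)=\sup_\psi\Big\{\int Q_s\psi\,d\nu_1-\int\psi\,d\nu_0\Big\}.
\]
\end{itemize}

By homogeneity, \eqref{contr} also holds for two nonnegative functions with the same mass and finite second moment. We put $t_0=1/(32\alpha_0)$ and, for $v\in L^2$,
\[
\|v\|_{-1}=\sup\Big\{\int v\psi\,d\mu:\ \psi\in W^{1,2},\ \|D\psi\|_2\le1\Big\}\in[0,\infty].
\]

\subsection{Three key estimates}

The first estimate approximates a constant background. Its proof uses the Gaussian weight of the classical integrated maximum principle; see \cite{Gr}.

\begin{lemma}[First estimate]\label{l:back}
Let $F\in L^2$, $\Lambda>0$ and $t<t_0$. As $j\to\infty$, the functions $P_t(\Lambda1_{B_{2j}}+F)$ converge to $\Lambda+P_tF$ in $L^2$ of every ball.
\end{lemma}

\begin{proof}
Let $p\in\partial\Ch(u)$, $p'\in\partial\Ch(u')$ and $z=u-u'-\Lambda$. Let $\omega\in W^{1,2}$ be Lipschitz with values in $[0,1]$. For $0<s<1$, (C2) gives
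\[
|D(u-s\omega^2z)|\le(1-s\omega^2)|Du|+s\omega^2|Du'|+2s\omega|z||\nabla\omega|.
\]
The same bound, with $u$ and $u'$ exchanged on the right, holds for $u'+s\omega^2z$. Insert these two functions in the subgradient inequalities at $u$ and $u'$, add, divide by $s$ and let $s\to0$. We obtain
\begin{equation}\label{cacc}
\int(p-p')\,\omega^2z\,d\mu\ge\int\omega^2\big(|Du|-|Du'|\big)^2d\mu-2\int\omega|z||\nabla\omega|\big(|Du|+|Du'|\big)\,d\mu.
\end{equation}

Let $u_s=P_s(\Lambda1_{B_{2j}}+F)$. We first use \eqref{cacc} with $u=u_s$, $u'=p'=0$ and
\[
\omega=\omega_s=\exp\Big(-\frac{r^2}{8(t_0-s)}\Big),\qquad r=(d(o,\cdot)-j)_+ .
\]
Outside $B_{2j}$ we have $\omega_s^2\le e^{-2\alpha_0d(o,\cdot)^2}$, so this weight is admissible by \eqref{growth}. It satisfies $\omega\,\partial_s\omega+2|\nabla\omega|^2\le0$. Since $2\omega|z||\nabla\omega||Du|\le\frac12\omega^2|Du|^2+2z^2|\nabla\omega|^2$, we get
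\[
\frac d{ds}\int(u_s-\Lambda)^2\omega_s^2\,d\mu\le-\int\omega_s^2|Du_s|^2d\mu .
\]
As $\omega_s=1$ on $B_j$, this gives a bound independent of $j$:
\[
\int_0^t\int_{B_j}|Du_s|^2d\mu\,ds\le C:=2\|F\|_2^2+2\Lambda^2\int e^{-2\alpha_0d(o,\cdot)^2}d\mu .
\]

We now use \eqref{cacc} with $u=u_s$, $u'=P_sF$ and $\omega=(1-d(o,\cdot)/j)_+$. Then $z_s=u_s-P_sF-\Lambda$ satisfies $\omega z_0=0$ and
\[
\frac12\frac d{ds}\|\omega z_s\|_2^2\le\frac2j\,\|\omega z_s\|_2\,\big(\|1_{B_j}Du_s\|_2+\|DP_sF\|_2\big).
\]
Hence $\|\omega z_t\|_2\le2\sqrt t\,(\sqrt C+\|F\|_2)/j$. Since $\omega\to1$ uniformly on balls, the lemma follows.
\end{proof}

\begin{lemma}[Second estimate]\label{l:dual}
For $F,G\in L^2$ and $t<t_0$,
\[
\|P_tF-P_tG\|_{-1}\le e^{-Rt}\|F-G\|_{-1}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Assume that $F$ and $G$ vanish outside a ball $B$, that $F,G\ge-C$ for some $C\ge0$, and that
\begin{equation}\label{local}
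\Big|\int(F-G)\psi\,d\mu\Big|\le N\Big(\int_B|\nabla\psi|^2d\mu\Big)^{1/2}\quad\text{for all bounded Lipschitz }\psi.
\end{equation}
We show that $\|P_tF-P_tG\|_{-1}\le e^{-Rt}N$.

Take $\Lambda>C$ and $B_{2j}\supset B$. The functions $f=\Lambda1_{B_{2j}}+F$ and $g=\Lambda1_{B_{2j}}+G$ are nonnegative, and they have the same mass by \eqref{local} with $\psi=1$. We estimate their distance by the Hopf--Lax argument of \cite{GKO}. Let $g_s=(1-s)g+sf$, so that $g_s\ge(\Lambda-C)1_B$. By (C5) and \eqref{local}, for bounded Lipschitz $\psi$ and almost every $s\in(0,1)$,
\[
\frac d{ds}\int Q_s\psi\,g_s\,d\mu\le-\frac{\Lambda-C}2\int_B|\nabla Q_s\psi|^2d\mu+N\Big(\int_B|\nabla Q_s\psi|^2d\mu\Big)^{1/2}\le\frac{N^2}{2(\Lambda-C)}.
\]
So $W_2^2(f\mu,g\mu)\le N^2/(\Lambda-C)$.

Let now $\psi\in\Lip_{bs}$. Then $Q_{1/\Lambda}\psi$ also has bounded support. By \eqref{contr} and (C5),
\[
\int Q_{1/\Lambda}\psi\,P_tf\,d\mu-\int\psi\,P_tg\,d\mu\le\frac{e^{-2Rt}\Lambda N^2}{2(\Lambda-C)}.
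\]
By Lemma~\ref{l:back}, the left-hand side converges as $j\to\infty$ to
\[
\Lambda\int(Q_{1/\Lambda}\psi-\psi)\,d\mu+\int Q_{1/\Lambda}\psi\,P_tF\,d\mu-\int\psi\,P_tG\,d\mu .
\]
Letting $\Lambda\to\infty$, Fatou's lemma and (C5) give
\[
\int\psi\,(P_tF-P_tG)\,d\mu\le\frac12\int|\nabla\psi|^2d\mu+\frac12e^{-2Rt}N^2 .
\]
By the definition of $\Ch$, this extends to all $\psi\in W^{1,2}$, with $\Ch(\psi)$ as the first term on the right. Optimizing over multiples of $\psi$ proves the claim.

\emph{Step 2.} In general let $v=F-G$ and $N=\|v\|_{-1}$, which we may assume finite. Let $\chi_k=(1-d(o,\cdot)/k)_+$. For bounded Lipschitz $\psi$,
\[
\int v\chi_k\psi\,d\mu\le N\|D(\chi_k\psi)\|_2\le N\Big(\int_{B_k}|\nabla\psi|^2d\mu\Big)^{1/2}+\frac Nk\Big(\int_{B_k}\psi^2d\mu\Big)^{1/2}.
\]
The right-hand side is a sum of two seminorms. By the Hahn--Banach theorem, the linear form on the left is a sum of two linear forms, each dominated by one of them. Hence there is $r_k$, vanishing outside $B_k$ and with $\|r_k\|_2\le N/k$, such that $v_k=\chi_kv-r_k$ satisfies \eqref{local} in place of $F-G$, with $B=B_k$. Note that $v_k\to v$ in $L^2$.

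Put $\tilde F_k=1_{B_k}\max(F,-k)$ and $\tilde G_k=1_{B_k}\max(G,-k)$. Then $e_k=v_k-\tilde F_k+\tilde G_k$ tends to $0$ in $L^2$. The functions $F_k=\tilde F_k+e_k^+$ and $G_k=\tilde G_k+e_k^-$ have difference $v_k$, so Step 1 applies to them. They converge to $F$ and $G$ in $L^2$. We conclude by the continuity of $P_t$ and the lower semicontinuity of $\|\cdot\|_{-1}$ in $L^2$.
\end{proof}

\begin{lemma}[Third estimate]\label{l:four}
Let $\phi,v,h\in W^{1,2}$ and $s>0$ be such that $v/s\in\partial\Ch(\phi)$. Then
\[
\Ch\Big(h+\frac{\phi+v}2\Big)+\Ch\Big(h-\frac{\phi+v}2\Big)-\Ch\Big(h+\frac{\phi-v}2\Big)-\Ch\Big(h-\frac{\phi-v}2\Big)\ge2sR\,\Ch(\phi).
\]
\end{lemma}

\begin{proof}
The subgradient inequality gives $\int v\psi\,d\mu\le s\|D\phi\|_2\|D\psi\|_2$ for all $\psi\in W^{1,2}$, and $\int v\phi\,d\mu=2s\,\Ch(\phi)$. Let $G\in W^{1,2}$ and $F=G+v$. By Lemma~\ref{l:dual}, $\int\phi\,(P_tF-P_tG)\,d\mu\le e^{-Rt}\int\phi v\,d\mu$ for $t<t_0$. Equivalently,
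\begin{equation}\label{pair}
\int\phi\,(F-P_tF)\,d\mu+\int(-\phi)(G-P_tG)\,d\mu\ge2s(1-e^{-Rt})\,\Ch(\phi).
\end{equation}
Apply (C4) with $H=F+r\phi$, $r>0$. Since $\Ch$ is lower semicontinuous,
\[
\limsup_{t\to0}\frac1t\int\phi\,(F-P_tF)\,d\mu\le\frac{\Ch(F+r\phi)-\Ch(F)}r .
\]
The same holds with $G$ and $-\phi$. Divide \eqref{pair} by $t$, and let $t\to0$ and then $r\to0$. We find that
\[
\partial_r^+\Ch(G+v+r\phi)-\partial_r^-\Ch(G+r\phi)\ge2sR\,\Ch(\phi)
\]
at $r=0$, where $\partial_r^\pm$ are the one-sided derivatives. As $G$ is arbitrary, this holds at every $r$. Integrate over $r\in[0,1]$ and take $G=h-(\phi+v)/2$.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{t:linear}}

Let $\theta_\delta(x)=\mathrm{dist}(x,2\delta\mathbb Z)$. For $h\in W^{1,2}$, we have $\theta_\delta(h)\to0$ in $L^2$ as $\delta\to0$, by dominated convergence. On the other hand $D\theta_\delta(h)=\theta_\delta'(h)Dh$, where we choose a version of $\theta'_\delta$ with values $\pm1$. This allows us to glue two differentials along an arbitrary Borel set.

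\begin{lemma}\label{l:glue}
For $\alpha,\beta$ in the cotangent module, let
\[
U_{\alpha,\beta}(\xi)=q(\xi+\alpha)+q(\xi-\alpha)-q(\xi+\beta)-q(\xi-\beta).
\]
Assume that $\int U_{\alpha,\beta}(Dh)\,d\mu\ge c$ for all $h\in W^{1,2}$. Then, for all $h_1,h_2\in W^{1,2}$ and every Borel set $A$,
\[
\int_AU_{\alpha,\beta}(Dh_1)\,d\mu+\int_{X\setminus A}U_{\alpha,\beta}(Dh_2)\,d\mu\ge c .
\]
\end{lemma}

\begin{proof}
The map $U_{\alpha,\beta}$ is local and even. So the left-hand side equals $\int U_{\alpha,\beta}(\xi_\delta)\,d\mu$ for every $\delta$, where $\xi_\delta=1_AD\theta_\delta(h_1)+1_{X\setminus A}D\theta_\delta(h_2)$. Let $\chi\in\Lip_{bs}$ take values in $[0,1]$, and put $h=\chi\theta_\delta(h_1)+(1-\chi)\theta_\delta(h_2)$. By (C2),
\[
|Dh-\xi_\delta|\le|\chi-1_A|\,\big(|Dh_1|+|Dh_2|\big)+\Lip(\chi)\big(\theta_\delta(h_1)+\theta_\delta(h_2)\big).
\]
This can be made arbitrarily small in $L^2$, by choosing first $\chi$ and then $\delta$. The norms $\|\xi_\delta\|_2$ do not depend on $\delta$, and $\xi\mapsto\int U_{\alpha,\beta}(\xi)\,d\mu$ is Lipschitz on bounded sets. The lemma follows.
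\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:linear}]
Fix $\phi,h\in W^{1,2}$ and let $\zeta=D\phi$. Choose $\delta_n\to0$ with $\|\theta_{\delta_n}(\phi)\|_2\le n^{-2}$. Let $\sigma_n=\theta'_{\delta_n}(\phi)$ and $A_n=\{\sigma_n=1\}$. If $k\in L^1$ vanishes on $\{|\zeta|=0\}$, then by (C2) the image of $k\mu$ under $\phi$ is absolutely continuous. The Riemann--Lebesgue lemma then gives
\begin{equation}\label{half}
\int_{A_n}k\,d\mu\longrightarrow\frac12\int k\,d\mu .
\end{equation}

Let $\phi_n$ minimize $\psi\mapsto\Ch(\psi)+\frac n2\|\psi-\phi-n\theta_{\delta_n}(\phi)\|_2^2$. Comparison with $\psi=\phi$ shows that $\phi_n\to\phi$ in $L^2$ and $\Ch(\phi_n)\le\Ch(\phi)+\frac1{2n}$. The Euler--Lagrange equation reads
\[
n^2v_n\in\partial\Ch(\phi_n),\qquad\text{where }v_n=\theta_{\delta_n}(\phi)+\frac{\phi-\phi_n}n .
\]
In particular $v_n\in W^{1,2}$ and $\|Dv_n-\sigma_n\zeta\|_2=O(1/n)$. Put
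\[
\alpha_n=\tfrac12(D\phi_n+\zeta),\qquad\beta_n=\tfrac12(D\phi_n-\zeta),\qquad U_n=U_{\alpha_n,\beta_n}.
\]
Both $\phi_n$ and $(\phi_n+\phi)/2$ tend to $\phi$ in $L^2$, with energies at most $\Ch(\phi)+o(1)$. By (C3), every weak limit of $|D\phi_n|$ or of $|\alpha_n|$ is therefore equal to $|\zeta|$, and the norms converge too. Thus
\begin{equation}\label{norms}
|D\phi_n|\to|\zeta|\quad\text{and}\quad|\alpha_n|\to|\zeta|\quad\text{in }L^2 .
\end{equation}

Apply Lemma~\ref{l:four} to $\phi_n$ and $v_n$, with $s=n^{-2}$. Then apply Lemma~\ref{l:glue} with $A=A_n$, $h_1=h$ and $h_2=(\phi_n+\phi)/2$. Up to an error $O(1/n)$ in $L^2$, the pair $\big(\frac12D(\phi_n+v_n),\frac12D(\phi_n-v_n)\big)$ equals $(\alpha_n,\beta_n)$ on $A_n$ and $(\beta_n,\alpha_n)$ elsewhere. So
\[
\int_{A_n}U_n(Dh)\,d\mu-\int_{X\setminus A_n}U_n(\alpha_n)\,d\mu\ge-O(1/n).
\]
By \eqref{norms}, $U_n(\alpha_n)=4q(\alpha_n)-q(D\phi_n)-q(\zeta)$ converges in $L^1$ to $2q(\zeta)$. Using \eqref{half} we get
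\begin{equation}\label{key}
\liminf_n\int_{A_n}U_n(Dh)\,d\mu\ge\Ch(\phi)\qquad\text{for every }h\in W^{1,2}.
\end{equation}

We use \eqref{key} twice. For $h=0$ we have $U_n(0)=2q(\alpha_n)-2q(\beta_n)$, and $\int_{A_n}2q(\alpha_n)\,d\mu\to\Ch(\phi)$. Hence
\[
\int_{A_n}q(\beta_n)\,d\mu\longrightarrow0 .
\]
Since $\alpha_n=\zeta+\beta_n$, it follows that for general $h$
\[
\int_{A_n}U_n(Dh)\,d\mu=\int_{A_n}\big(q(Dh+\zeta)+q(Dh-\zeta)-2q(Dh)\big)\,d\mu+o(1).
\]
The last integrand vanishes on $\{|\zeta|=0\}$. So \eqref{half} and \eqref{key} give
\[
\Ch(h+\phi)+\Ch(h-\phi)\ge2\Ch(h)+2\Ch(\phi).
\]
This holds for all $h,\phi\in W^{1,2}$. Applied to $h+\phi$ and $h-\phi$, it gives the opposite inequality. Thus $\Ch$ satisfies the parallelogram identity.
\end{proof}

\section{From linearity to the curvature-dimension condition}\label{s:rcd}

\subsection{The heat kernel}

Assume \eqref{growth} and \eqref{contr}. By Theorem~\ref{t:linear}, $2\Ch$ is a strongly local Dirichlet form with carr\'e du champ $|Df|^2$, and $P_t$ is linear and symmetric \cite{AGS14,AGMR}. We recall Kuwada's duality argument \cite{K10} (see also \cite[Sec.~3.2]{AGS15}), to make clear that it does not use the Sobolev-to-Lipschitz property.

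The measures $f\mu$ with $f\in\cD$ are dense in $\mathcal P_2(X)$. So $P_t$ extends to an affine $e^{-Rt}$-Lipschitz map on $\mathcal P_2(X)$. Let $p_t^x=P_t\delta_x$ and $\tP_t\psi(x)=\int\psi\,dp_t^x$. If $\psi$ is bounded and Lipschitz, so is $\tP_t\psi$, and $\int\psi\,dP_t\nu=\int\tP_t\psi\,d\nu$. Indeed this holds for finitely supported $\nu$, hence for all $\nu\in\mathcal P_2(X)$. By symmetry, $\tP_t\psi$ is a version of $P_t\psi$. This extends to bounded Borel functions $\psi$ by a monotone class argument.

For bounded Lipschitz $\psi$, let $k_r(z)=\sup_{0<d(z,z')<r}|\psi(z)-\psi(z')|/d(z,z')$. Then
\[
|\psi(z)-\psi(z')|\le k_r(z)\,d(z,z')+2\|\psi\|_\infty\,d(z,z')^2/r^2 .
\]
Integrate against an optimal coupling of $p_t^x$ and $p_t^y$, and let $y\to x$ and then $r\to0$. This gives
\begin{equation}\label{slope}
|\nabla\tP_t\psi|^2\le e^{-2Rt}\,\tP_t(|\nabla\psi|^2)\quad\text{everywhere on }X.
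\end{equation}
By (C3) we deduce that $|DP_tf|^2\le e^{-2Rt}P_t(|Df|^2)$ for $f\in W^{1,2}$. We now apply \cite[Cor.~2.3]{AGS15}, which is a statement on abstract Dirichlet forms. It says that this estimate is equivalent to condition (d) of Definition~\ref{d:rcd} with $m=\infty$, and that it implies
\begin{equation}\label{poinc}
2J_R(t)\,|DP_tf|^2\le P_t(f^2)-(P_tf)^2\le2J_{-R}(t)\,P_t(|Df|^2),\qquad J_R(t)=\int_0^te^{2Ru}du .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{c:infty}]
We have just derived (b) and (d) from \eqref{growth} and \eqref{contr}. Conversely, \eqref{contr} holds on every $\RCD(R,\infty)$ space \cite{AGS14,AGMR}.
\end{proof}

\subsection{What the dimensional term gives}

From now on $(X,d)$ is a length space satisfying (iii). Then \eqref{contr} holds, and
\begin{equation}\label{L2}
\int_0^te^{2Ru}\big(\Ent(P_uf)-\Ent(P_ug)\big)^2du\le\frac m2\,W_2^2(f\mu,g\mu),\qquad f,g\in\cD .
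\end{equation}

\begin{lemma}\label{l:growth}
There is $C$ such that $\mu(B_r)\le e^{C(1+r)}$ for all $r>0$. In particular \eqref{growth} holds.
\end{lemma}

\begin{proof}
Let $f=1_{B_r}/\mu(B_r)$ and $g=1_{B_1}/\mu(B_1)$. Since $P_uf\le1/\mu(B_r)$, we have $\Ent(P_uf)\le-\log\mu(B_r)$. There are a constant $C_0$ and a set of times $u\in(0,1)$ of positive measure, both independent of $r$, on which $\Ent(P_ug)\ge-C_0$. As $W_2(f\mu,g\mu)\le r+1$, \eqref{L2} with $t=1$ bounds $(\log\mu(B_r)-C_0)_+$ by a multiple of $r+1$.
\end{proof}

So the previous subsection applies. We use three standard consequences of \eqref{growth} and linearity. The entropy is lower semicontinuous on $\mathcal P_2(X)$. It is nonincreasing along the flow, by Jensen's inequality. Finally, for $\rho\in\cD$,
\begin{equation}\label{neg}
\int(\rho\log\rho)^-d\mu\le C+\alpha_0\int d(o,\cdot)^2\rho\,d\mu .
\end{equation}

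\begin{lemma}\label{l:kernel}
Let $t>0$ and $x,y\in X$, and let $g\in\cD$ have finite entropy. Then
\begin{equation}\label{ent}
\Ent(p_t^x)\le\Ent(g)+\sqrt{\frac m{2J_R(t)}}\;W_2(\delta_x,g\mu).
\end{equation}
In particular $p_t^x\ll\mu$. Moreover, in the total variation norm,
\begin{equation}\label{tv}
\|p_t^x-p_t^y\|^2\le4\sqrt{\frac m{J_R(t)}}\;d(x,y).
\end{equation}
\end{lemma}

\begin{proof}
For $f\in\cD$ and $0<u\le t$ we have $\Ent(P_tf)-\Ent(g)\le\Ent(P_uf)-\Ent(P_ug)$. Insert this in \eqref{L2} and let $f\mu\to\delta_x$ to get \eqref{ent}.

Next let $f_1,f_2\in\cD$ and $h=(f_1+f_2)/2$, so that $W_2(f_i\mu,h\mu)\le W_2(f_1\mu,f_2\mu)/\sqrt2$. By linearity,
\[
I(u):=\frac12\sum_{i=1}^2\big(\Ent(P_uf_i)-\Ent(P_uh)\big)=\frac12\sum_{i=1}^2\int P_uf_i\log\frac{P_uf_i}{P_uh}\,d\mu .
\]
Pinsker's inequality and the contraction in $L^1$ give $I(u)\ge\frac18\|P_tf_1-P_tf_2\|_1^2$ for $u\le t$. On the other hand \eqref{L2} gives $\int_0^te^{2Ru}I(u)^2du\le\frac m4W_2^2(f_1\mu,f_2\mu)$. Hence
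\[
\|P_tf_1-P_tf_2\|_1^2\le4\sqrt{m/J_R(t)}\;W_2(f_1\mu,f_2\mu).
\]
Letting $f_1\mu\to\delta_x$ and $f_2\mu\to\delta_y$ proves \eqref{tv}.
\end{proof}

\begin{proposition}\label{p:SL}
The space has the Sobolev-to-Lipschitz property.
\end{proposition}

\begin{proof}
Let $f\in W^{1,2}$ with $|Df|\le1$. By truncation we may assume that $f$ is bounded.

\emph{Step 1: $f$ has a $16\sqrt m$-Lipschitz version.} By \eqref{tv}, the functions $\tP_tf$ and $\tP_t(f^2)$ are continuous. So \eqref{poinc} shows that the variance of $f$ under $p_t^x$ is at most $2J_{-R}(t)$, for every $x$. Let $\varepsilon_t=\frac14\sqrt{J_R(t)/m}$. If $d(x,y)\le\varepsilon_t$, the measure $\nu=p_t^x\wedge p_t^y$ has mass at least $1/2$ by \eqref{tv}. Therefore
\[
|\tP_tf(x)-\tP_tf(y)|\le\sqrt2\,\Big(\|f-\tP_tf(x)\|_{L^2(\nu)}+\|f-\tP_tf(y)\|_{L^2(\nu)}\Big)\le4\sqrt{J_{-R}(t)} .
\]
In a length space, any two points $x,y$ are joined by at most $1+d(x,y)/\varepsilon_t$ steps of length at most $\varepsilon_t$. Thus
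\[
|\tP_tf(x)-\tP_tf(y)|\le4\sqrt{J_{-R}(t)}+16\sqrt{mJ_{-R}(t)/J_R(t)}\;d(x,y).
\]
Let $t\to0$ along a sequence for which $\tP_tf\to f$ almost everywhere. This proves the claim.

\emph{Step 2: the constant is $1$.} By (C3) and truncation, there are $f_n\in\Lip_{bs}$ with $\|f_n\|_\infty\le\|f\|_\infty$ and $|\nabla f_n|\le k_n$, where $f_n\to f$ and $k_n\to|Df|$ in $L^2$. Fix $t>0$ and let $F_n=\tP_tf_n$. The first inequality in \eqref{poinc} bounds $|DF_n|$ uniformly. So by Step 1 the Lipschitz constants of the $F_n$ are bounded independently of $n$.

By \eqref{slope}, $|\nabla F_n|^2\le e^{-2Rt}P_t(k_n^2)$ almost everywhere, and $P_t(k_n^2)\to P_t(|Df|^2)\le1$ in $L^1$. Along a subsequence we thus have $\limsup_n|\nabla F_n|\le e^{-Rt}$ almost everywhere. Since $p_t^x\ll\mu$ and the $|\nabla F_n|$ are uniformly bounded, \eqref{slope} and Fatou's lemma give
\[
\limsup_n|\nabla\tP_tF_n|(x)\le e^{-2Rt}\qquad\text{for \emph{every} }x\in X.
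\]
These slopes are uniformly bounded too. We integrate them along rectifiable curves and use Fatou's lemma again. As $X$ is a length space,
\[
\limsup_n|\tP_tF_n(x)-\tP_tF_n(y)|\le e^{-2Rt}d(x,y).
\]
Now $\tP_tF_n\to P_{2t}f$ in $L^2$. So $P_{2t}f$ has an $e^{-2Rt}$-Lipschitz version, and we conclude by letting $t\to0$.
\end{proof}

By Corollary~\ref{c:infty}, the space is $\RCD(R,\infty)$.

\begin{lemma}\label{l:proper}
Closed bounded subsets of $X$ are compact.
\end{lemma}

\begin{proof}
On an $\RCD(R,\infty)$ space the curve $t\mapsto p_t^x$ is continuous in $\mathcal P_2(X)$ on $[0,\infty)$, and it is a gradient flow of the entropy \cite{AGMR}. The energy identity gives
\[
W_2^2(p_{t/2}^x,p_t^x)\le\frac t2\big(\Ent(p_{t/2}^x)-\Ent(p_t^x)\big).
\]
Let $B$ be a ball, $x\in B$ and $0<t\le1$. Below, the constants do not depend on $x$ or $t$. By \eqref{contr} and the continuity of $t\mapsto p_t^o$, the second moments of the $p_t^x$ are bounded. So \eqref{neg} and \eqref{ent} give $-C\le\Ent(p_t^x)\le C/\sqrt t$. Hence $W_2(p^x_{t/2},p^x_t)\le Ct^{1/4}$, and a dyadic summation gives $W_2(\delta_x,p_t^x)\le Ct^{1/4}$.

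Given $r>0$, we can therefore fix $t$ such that $p_t^x(B_r(x))\ge1/2$ for all $x\in B$. For this $t$, the densities $\rho$ of the measures $p_t^x$, $x\in B$, have $\int(\rho\log\rho)^+d\mu$ bounded. They are thus uniformly integrable, and so $\inf_{x\in B}\mu(B_r(x))>0$. Since $\mu$ is finite on bounded sets, $B$ contains no infinite $2r$-separated set. Hence $B$ is totally bounded.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{t:main}}

It remains to finish the proof of (iii) $\Rightarrow$ (i). We have shown that the space satisfies (a), (b) and (c) of Definition~\ref{d:rcd}, that it is $\RCD(R,\infty)$, and that it is locally compact. An $\RCD(R,\infty)$ space, with the form $2\Ch$, is a Riemannian energy measure space whose intrinsic distance is $d$ \cite{AGS15}.

We can now apply the theorem of Bolley, Gentil, Guillin and Kuwada \cite[Thm.~1]{BGGK} (see also Theorem~8 of the arXiv version). It states that, on a locally compact Riemannian energy measure space satisfying \eqref{growth}, inequality \eqref{weak} for all $f,g\in\cD$ and $t\ge0$ is equivalent to condition (d). Thus the space is $\RCD(R,m)$.\qed

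\medskip
Only (ii) required $m>1$. The equivalence of (i) and (iii) holds for all $0<m<\infty$: the proof of the converse is unchanged, and the direct implication is in \cite{BGGK}.

\section{On the remaining hypotheses}\label{s:hyp}

The length assumption cannot be removed from the implication (iii) $\Rightarrow$ (i).

\begin{example}
Let $X=[0,1]$, with the Lebesgue measure and the chordal distance $d(x,y)=2\sin(|x-y|/2)$. Local Lipschitz constants are the Euclidean ones, so $P_t$ is the Neumann heat flow. The cost $d^2=2(1-\cos(x-y))$ is a convex function of $x-y$, so monotone couplings are optimal. For $t>0$, the quantile functions $Y_t,Z_t:[0,1]\to[0,1]$ of $P_tf$ and $P_tg$ solve $\partial_tY=-\partial_p(1/\partial_pY)$ and agree at both endpoints. With $\lambda=\partial_pZ/\partial_pY$, an integration by parts gives
\[
w'(t)=-2\int_0^1\cos(Y-Z)\Big(\lambda+\frac1\lambda-2\Big)dp\le-\Big(\int_0^1\log\lambda\,dp\Big)^2=-a(t)^2 .
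\]
So \eqref{weak} holds with $R=0$ and $m=2$. But the function $x\mapsto x$ violates the Sobolev-to-Lipschitz property.
\end{example}

Similarly, the Sobolev-to-Lipschitz property cannot be removed from Corollary~\ref{c:infty}, even on a length space. Proposition~\ref{p:SL} is therefore a real effect of the dimensional term.

\begin{example}
Let $X=[0,1]$, with the Euclidean distance and a purely atomic probability measure of full support. Then $\Ch\equiv0$ and $P_t$ is the identity. So \eqref{contr} holds with $R=0$, while the Sobolev-to-Lipschitz property fails.
\end{example}

For $m=\infty$ one question is left open. Theorem~\ref{t:linear} and Corollary~\ref{c:infty} still assume the growth condition \eqref{growth}. It holds on every $\RCD(R,\infty)$ space, and in the proof of Theorem~\ref{t:linear} it enters only through Lemma~\ref{l:back}. We have not been able to remove it. For finite $m$ the question does not arise, by Lemma~\ref{l:growth}.

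\end{document}
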